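\documentclass{article}
\usepackage{amssymb,amsmath}

\newcounter{punct}[section]
\renewcommand{\thepunct}{\thesection.\arabic{punct}}
\def\punct{\refstepcounter{punct}\thepunct.\ }
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\Re}{\mathop{\mathrm{Re}}\nolimits}
\renewcommand{\Im}{\mathop{\mathrm{Im}}\nolimits}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\E{\mathbb E}
\def\cL{\mathcal L}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cP{\mathcal P}
\def\kappa{\varkappa}\def\epsilon{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\la{\langle}\def\ra{\rangle}\def\ov{\overline}\def\wt{\widetilde}
\def\sm{\smallskip}

\begin{document}

\begin{center}
\Large\bf Fishnet integrals\\ and a proof of the Zamolodchikov formula
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
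\end{center}

{\small
We find the growth rate of conformally invariant integrals
$\int\prod|x_p-x_q|^{-2a}$, where $x_p\in\R^d$, $d\ge2$, and the product runs over
the edges of a large piece of a square, honeycomb or triangular lattice.
The answer is the formula predicted by Zamolodchikov in 1980. We deduce the critical
coupling of the fishnet theory, and the free energy of the lattice model on $\Z\times\R$
built from the complex analog of the de Branges--Wilson integral.
The main tools are a beta-integral on a graph with $n^2$ vertices and
an $n$-dimensional index transform.}

\section{The statement}

{\bf\punct Beta-integrals as local moves.}
Fix an integer $d\ge2$ and set
$$
\mu=d/2,\qquad D_a(x)=|x|^{-2a}\quad(x\in\R^d),\qquad
\gamma(a)=\frac{\Gamma(a)}{\Gamma(\mu-a)}.
$$
For $\Re\alpha_j>0$, $\alpha_1+\alpha_2+\alpha_3=\mu$, we have the classical
{\it star-triangle identity}
\begin{multline}
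\int_{\R^d}\prod_{j=1}^3D_{\mu-\alpha_j}(x_j-y)\,dy=\\=
\pi^\mu\gamma(\alpha_1)\gamma(\alpha_2)\gamma(\alpha_3)\,
D_{\alpha_1}(x_2-x_3)D_{\alpha_2}(x_1-x_3)D_{\alpha_3}(x_1-x_2).
\label{eq:star}
\end{multline}
Here and below a point may be sent to $\infty$; the factors containing it are then
omitted. For $x_3=\infty$ we get the law $P^tP^{t'}=P^{t+t'}$ for the Riesz operators
$$
P^tf=\frac1{\pi^\mu\gamma(t)}\,D_{\mu-t}*f=(-\Delta/4)^{-t}f.
$$
If $d=2$, then $\gamma(a)$ is the value $\Gamma^\C(a|a)$ of the gamma function of the
complex field, $\Gamma^\C(a|a')=i^{a-a'}\Gamma(a)/\Gamma(1-a')$, and this law is the
beta function of \cite{GGR}. Neretin's integral over $\Z\times\R$ \cite{Ner}
is a law of the same kind, see (\ref{eq:chain}).

Such identities are the local moves of solvable lattice models. The basic question
about a model is its free energy, that is, the growth rate of the integral assembled from many
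copies of the integrand. We answer this question for both families.

\sm

{\bf\punct Fishnet integrals.}
Take the square lattice with vertices $(j+\frac12,k+\frac12)$, where $j+k$ is even,
and with edges of length $\sqrt2$. An edge is labelled by its midpoint $(j,k)\in\Z^2$.
Given two sequences $u_j$, $v_k$, assign to $e=(j,k)$ the exponent
\begin{equation}
a_e=\tfrac\mu2+(-1)^{j+k}(u_j-v_k).
\label{eq:ae}
\end{equation}
The four exponents at each vertex sum to $d$; this is the condition of conformal invariance.
For a finite set $\Omega$ of vertices put
\begin{equation}
Z(\Omega)=\int\prod_{e=pq\subset\Omega}D_{a_e}(x_p-x_q)
\prod_{p\in\Omega}\frac{dx_p}{(1+|x_p|^2)^{b_p}},
\label{eq:Z}
\end{equation}
where $b_p$ is the sum of $a_e$ over the edges at $p$ that leave $\Omega$.
Each boundary factor $(1+|x|^2)^{-a}$ is comparable to $D_a*\varphi$, for a fixed nonzero
test function $\varphi\ge0$. So (\ref{eq:Z}) is a Feynman diagram with smeared external legs.
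It is also a model on the sphere with free boundary:
$$
Z(\Omega)=\int\prod_{pq\subset\Omega}[x_p,x_q]^{-2a_e}\prod_{p}\frac{dx_p}{(1+|x_p|^2)^{d}},
\qquad [x,y]^2=\frac{|x-y|^2}{(1+|x|^2)(1+|y|^2)}.
$$
Since $[x,y]\le1$, for $a_e\ge0$ we have
\begin{equation}
Z(\Omega\sqcup\Omega')\ge Z(\Omega)\,Z(\Omega').
\label{eq:super}
\end{equation}

{\bf\punct The statement.}
For $|\Re a|<\mu$ define
\begin{equation}
\ln\kappa(a)=a\ln\pi+\int_0^\infty
\Bigl(\frac{2\sinh at}{(1-e^{-t})(1+e^{\mu t})}-ae^{-t}\Bigr)\frac{dt}t.
\label{eq:kappa}
\end{equation}
Fix a bounded set in $\R^2$ whose boundary has measure zero. Let $\Omega_L$
be the set of vertices in its $L$-fold dilation.

\begin{theorem}
\label{th:1}
Let $d\ge2$, $\delta>0$. Let $u_j$, $v_k$ be real sequences such that
$0\le a_e\le\mu-\delta$ for all edges. Then $Z(\Omega_L)$ is finite, and
\begin{equation}
\ln Z(\Omega_L)=\sum_{e\subset\Omega_L}\ln\kappa(a_e)+o(L^2),\qquad L\to\infty.
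\label{eq:main}
\end{equation}
\end{theorem}

For the homogeneous lattice ($u_j=\mathrm{const}$, $v_k=0$) the exponents are $a$ and $\mu-a$,
and $Z^{1/|\Omega_L|}\to\kappa(a)\kappa(\mu-a)$. For $a=\mu/2$ this limit equals
$$
\frac{\Gamma(1/4)^4}{4\pi}\quad\text{if $d=2$},\qquad\qquad
\pi^3\,\frac{\Gamma(5/4)^2}{\Gamma(3/4)^2}\quad\text{if $d=4$}.
$$
Sequences of period 2 give any four exponents with sum $d$. If one of them is $0$,
we get the honeycomb lattice with three exponents in $(0,\mu)$ whose sum is $d$.
We shall see that (\ref{eq:main}) also holds for the triangular lattice
with three positive exponents whose sum is $\mu$.

Next, consider a cylinder. Let $X(x)=\prod_{k\in\Z/N\Z}D_a(x_k-x_{k+1})$. The
{\it graph-building operator} $\cB_N$ in $L^2(\R^{dN})$, in its symmetric form, has the kernel
$$
X(x)^{1/2}\prod_kD_{\mu-a}(x_k-y_k)\,X(y)^{1/2}.
$$

\begin{theorem}
\label{th:2}
Let $0<a<\mu$. The operator $\cB_N$ is bounded for $N>\mu/(\mu-a)$, and
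$\lim_{N\to\infty}\|\cB_N\|^{1/N}=\kappa(a)\kappa(\mu-a)$.
\end{theorem}

In the four-dimensional fishnet theory \cite{GK} a vertex carries the factor $g^2/\pi^2$.
So the radius of convergence of the series $\sum_M(g^2/\pi^2)^{NM}\cB_N^M$ tends to
$g_c=\Gamma(3/4)/(\sqrt\pi\,\Gamma(5/4))=0.76\dots$

\sm

{\bf\punct The model on $\Z\times\R$.}
Let $d=2$. Let $\Lambda$ be the set of all $\lambda=(k+is)/2$, $k\in\Z$, $s\in\R$, with the
measure $d\lambda=\frac18|k+is|^2ds$ on each line. Write $\Gamma^\C(c+\lambda)$ for
$\Gamma^\C(c+\lambda|c-\ov\lambda)$ and set
$$
W_a(\lambda,\nu)=\prod_{\pm,\pm}\Gamma^\C\bigl(\tfrac{1-a}2\pm\lambda\pm\nu\bigr).
$$
For $0\le a<1$ these are the positive Boltzmann weights of Kels \cite{Kel}.
If $\Re t,\Re t'>0$ and $\Re(t+t')<1$, then
\begin{equation}
\int_\Lambda W_{1-t}(\lambda,\nu)\,W_{1-t'}(\nu,\lambda')\,d\nu=
\pi\,\frac{\gamma(t)\gamma(t')}{\gamma(t+t')}\,W_{1-t-t'}(\lambda,\lambda').
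\label{eq:chain}
\end{equation}
For imaginary $\lambda$, $\lambda'$ this is the integral of \cite{Ner}, with another
normalization of the measure. The general case is in \cite{DM}, \cite{SS}. Put
$$
Z_\Lambda(\Omega)=\int\prod_{e=pq\subset\Omega}W_{a_e}(\lambda_p,\lambda_q)
\prod_{p\in\Omega}\frac{d\lambda_p}{(1+|\lambda_p|^4)^{b_p}}.
$$

\begin{theorem}
\label{th:3}
For the homogeneous lattice with exponents $a$, $1-a$, where $0<a<1$, formula
{\rm(\ref{eq:main})} holds with $Z_\Lambda$ in place of $Z$.
\end{theorem}

{\bf\punct Earlier work.}
The formula for the free energy is due to Zamolodchikov \cite{Zam}. He used the inversion
method (see \cite{Bax}). In this method one writes the functional equations (\ref{eq:func}) below
and selects a solution by {\it assuming} that it is analytic and has no zeros in a strip.
Basso and Zhong \cite{BZ} recovered $g_c$ from the thermodynamic Bethe ansatz, which also rests
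on hypotheses; the density of type $1/\cosh$ used in Section 4 is familiar from that approach.
To our knowledge the formula had not been proved in any dimension.

The limit does depend on the boundary conditions. If all the legs on each side of a
rectangle end at one point, the growth rate is different and depends on the aspect ratio \cite{BDKKZ}.

The functions $\Psi_u$ of Section 3, and the way of computing their scalar products by moving a line
through a diagram, come from Derkachov, Korchemsky and Manashov \cite{DKM}. See
\cite{DKO} for fishnets with $d=2$ and \cite{DFO} for general $d$. For $d=2$ the
corresponding transform was proved to be unitary by Manashov \cite{Man}. We prove
here everything that we need about $\Psi_u$. The energy estimate in Lemma \ref{l:gas} is a
standard device of random matrix theory, cf. \cite{BG}.

\sm

{\bf\punct Further structure of the paper.}
In Section 2 we get the upper estimate by complex interpolation. In Section 3 we evaluate
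a beta-integral and deduce two identities for an index transform; this reverses the order of
\cite{Ner}, where a beta-integral is read off from a unitary transform. In Section 4 these
identities give a trial function which shows that the upper estimate is sharp for $a_e=\mu/2$.
In Section 5 the maximum principle extends this to all exponents, and we prove the
theorems. Section 6 contains remarks.

The letters $C$, $c$ denote positive constants. They never depend on the size of the graph.

\section{The upper estimate}

{\bf\punct The function $\kappa$.}
Malmst\'en's formula for $\ln\Gamma$ gives
\begin{equation}
\ln\gamma(a)=\int_0^\infty\Bigl(\frac{e^{-at}-e^{-(\mu-a)t}}{1-e^{-t}}-(\mu-2a)e^{-t}\Bigr)\frac{dt}t,
\qquad 0<\Re a<\mu.
\label{eq:malm}
\end{equation}
Comparing with (\ref{eq:kappa}), we get
\begin{equation}
\kappa(a)\kappa(-a)=1,\qquad \kappa(\mu-a)=\pi^{\mu-2a}\gamma(a)\,\kappa(a).
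\label{eq:func}
\end{equation}
Also $|\kappa(a)|=1$ for imaginary $a$. Splitting the integral (\ref{eq:kappa}) at $t=1/|a|$, we see that
$\ln\kappa(a)=O(|a|\ln|a|)$ at infinity in closed substrips of $|\Re a|<\mu$.

By (\ref{eq:func}), $1/\kappa$ is holomorphic on $0\le\Re a\le\mu$ and has a zero at $a=\mu$.
Therefore $D_a/\kappa(a)$ is a holomorphic family of distributions on this closed strip,
of growth at most $e^{C|a|^2}$. It has two properties:

(i) for $\Re a=0$ it is a function of modulus $1$;

(ii) for $\Re a=\mu$ the convolution with it is unitary, since it equals
$\pi^{2t}\kappa(t)^{-1}P^t$ with imaginary $t=\mu-a$.

\sm

{\bf\punct One row.}
Let $v_0,\dots,v_{2n-1}$ be imaginary and $a_k=\frac\mu2-(-1)^k(u-v_k)$. Define an operator
$T_n(u):L^2(\R^{d(n-1)})\to L^2(\R^{dn})$ by
\begin{multline*}
T_n(u)f(x)=(1+|x_1|^2)^{-a_0}(1+|x_n|^2)^{-a_{2n-1}}\times\\\times
\int\prod_{k=1}^{n-1}D_{a_{2k-1}}(x_k-y_k)\,D_{a_{2k}}(x_{k+1}-y_k)\,f(y)\,dy.
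\end{multline*}

\begin{lemma}
\label{l:row}
For $|\Re u|<\mu/2$ the integral converges absolutely for almost all $x$, and
$\|T_n(u)\|\le C_0\prod_{k=1}^{2n-2}|\kappa(a_k)|$, where $C_0=\|(1+|x|^2)^{-\mu}\|_{L^2}$.
\end{lemma}

{\sc Proof.} Let $f$ be a finite sum of products $\prod f_k(y_k)$ with $f_k\in C_c^\infty$. Let $g$ be
continuous, with compact support in the set where $x_k\ne x_{k+1}$ for all $k$. Consider
$$
F(u)=\la T_n(u)f,g\ra\Big/\prod\nolimits_{k=1}^{2n-2}\kappa(a_k).
$$
The two factors containing $y_k$ are singular at different points. Hence $F$ is holomorphic on the
closed strip $|\Re u|\le\mu/2$, with growth at most $e^{C|u|^2}$.

Let $\Re u=\mu/2$, and fix $x_n$. For $k=n-1,\dots,1$ in turn, we multiply by the normalized
factor $D_{a_{2k}}(x_{k+1}-y_k)$ and then apply the normalized convolution that takes $y_k$ to $x_k$.
By (i), (ii) all these steps are unitary. The weight at $x_1$ has modulus $1$, and the weight at
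$x_n$ has $L^2$-norm $C_0$. So $|F(u)|\le C_0\|f\|\,\|g\|$. On the line $\Re u=-\mu/2$
we fix $x_1$ and go in the other direction.

By the Phragm\'en--Lindel\"of principle the bound holds in the strip. For real parameters the kernel is
positive, so the bound extends to all $f,g\in L^2$ by monotone convergence. This also gives
absolute convergence for complex parameters. \hfill$\square$

\sm

{\bf\punct Rectangles.}
For even $J$, $K$ let $R$ be the set of the ends of the edges $(j,k)$ with $1\le j\le J$, $1\le k\le K$.
We call $R$, and its shifts by vectors in $2\Z^2$, {\it rectangles}.

\begin{lemma}
\label{l:rect}
Let $u_j$, $v_k$ be complex, with $|\Re(u_j-v_k)|<\mu/2$. Then $Z(R)$ converges absolutely, and
$|Z(R)|\le C_1^{J+K}\prod_{e\subset R}|\kappa(a_e)|$, where $C_1=\max(C_0,1)^2$.
\end{lemma}

{\sc Proof.} The integral does not involve $u_0$, $u_{J+1}$, $v_0$, $v_{K+1}$; we set them to zero.
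First let all $v_k$ be imaginary, and $n=K/2+1$. Then $Z(R)$ is a matrix element of a
product of $J$ operators, which are alternately of the type $T_n$ and of the transposed type. Both vectors
in this matrix element have modulus $\prod_{k=1}^n(1+|x_k|^2)^{-\mu}$. So Lemma \ref{l:row} gives the claim.
The case of imaginary $u_j$ is symmetric.

In general, add a common constant to all $u_j$, $v_k$ so that $\max\Re v_k=-\min\Re v_k$.
Then $\max|\Re u_j|+\max|\Re v_k|<\mu/2$. Choose $t\in(0,1)$ such that
$|\Re u_j|<t\mu/2$ and $|\Re v_k|<(1-t)\mu/2$. For $0\le\Re\zeta\le1$ replace
$$
\Re u_j\ \text{ by }\ \frac\zeta t\,\Re u_j,\qquad\quad
\Re v_k\ \text{ by }\ \frac{1-\zeta}{1-t}\,\Re v_k.
$$
On the two boundary lines we are in the cases already treated. By H\"older's inequality,
$Z(R)$ converges absolutely and is bounded on the whole strip. Apply the Phragm\'en--Lindel\"of principle to
$Z(R)/\prod\kappa(a_e)$ and put $\zeta=t$. \hfill$\square$

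\section{A beta-integral and an index transform}

{\bf\punct Layers.}
Write $D^\pm_u=D_{\mu/2\pm u}$ and $\omega(u)=\gamma(\mu/2-u)$. For $|\Re u|,|\Re v|<\mu/2$ and distinct
points $p,q,p',q'$, let
$$
S(u,v)=\int D^+_u(y-p)\,D^-_u(y-q)\,D^-_v(y-p')\,D^+_v(y-q')\,dy.
$$
We have the {\it exchange relation}
\begin{equation}
D_{v-u}(p-p')\,S(u,v)=D_{v-u}(q-q')\,S(v,u).
\label{eq:exch}
\end{equation}
Indeed, let $\Re(v-u)>0$. Use (\ref{eq:star}) to turn the triangle $p,p',y$ into a star with center $y'$,
and then to integrate over $y$. The two constants cancel, and the remaining integral over $y'$ is $S(v,u)$.
The general case follows by analytic continuation. The relation persists if $q$ or $q'$ is $\infty$.

Define the {\it layer operator}, from functions of $n-1$ points to functions of $n$ points:
$$
\cL_n(u)f(x)=\int\prod_{k=1}^nD^-_u(x_k-y_{k-1})\,D^+_u(x_k-y_k)\;f(y_1,\dots,y_{n-1})\,dy,
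$$
where $y_0=0$, $y_n=\infty$. For $u=(u_1,\dots,u_n)$ set
$$
\Psi_u=\cL_n(u_1)\cL_{n-1}(u_2)\cdots\cL_1(u_n)\,1.
$$
This function has two symmetries.

First, $\cL_n(u)\cL_{n-1}(v)=\cL_n(v)\cL_{n-1}(u)$. To see this, write
$D^-_u(x_1)=D^-_v(x_1)D_{v-u}(x_1)$ and move the last factor by (\ref{eq:exch}) through the
integrations over $y_1,\dots,y_{n-1}$. It ends up joining $x_n$ to $\infty$. So $\Psi_u$ is symmetric in $u$.

Second, let $x^*=x/|x|^2$ and consider the unitary operator
$$
If(x_1,\dots,x_n)=f(x_n^*,\dots,x_1^*)\prod|x_k|^{-d}.
$$
From $|x^*-y^*|=|x-y|/(|x|\,|y|)$ we get $I\cL_n(u)=\cL_n(-u)I$. Hence $I\Psi_u=\Psi_{-u}$.

\sm

{\bf\punct The beta-integral.}

\begin{proposition}
\label{pr:beta}
Let $\Re u_j>0$, $\Re v_j>0$, and let $s=\sum(u_j+v_j)$ satisfy $\Re s<\mu/2$. Then for almost all $x_n$
\begin{multline}
\int\Psi_u(x)\Psi_v(x)\,dx_1\dots dx_{n-1}=\\=
\pi^{\mu(n^2-1)}\,\frac{\prod_{j,k}\gamma(u_j+v_k)}{\gamma(s)}
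\prod_j\bigl(\omega(u_j)\omega(v_j)\bigr)^{n-1}\,|x_n|^{2s-d},
\label{eq:beta}
\end{multline}
and all the integrations converge absolutely.
\end{proposition}

{\sc Proof.} By analyticity it is enough to treat real parameters. Then all integrands are positive, and we may
integrate in any order. Put $\beta(u,v)=\pi^\mu\gamma(u+v)\omega(u)\omega(v)$.

We use the following {\it move} twice. Take a row of integration points $x_1,\dots,x_m$. Suppose that $x_k$ is joined to
$y_{k-1},y_k$ by $D^-_u,D^+_u$, and to $z_{k-1},z_k$ by $D^-_v,D^+_v$, where $y_0=z_0=0$. By (\ref{eq:star}),
the integral over $x_1$ equals
$$
\beta(u,v)\,D^-_v(y_1)\,D^-_u(z_1)\,D_{u+v}(y_1-z_1).
$$
Relation (\ref{eq:exch}), with $-u$ in place of $u$, carries the last factor along the row and turns it into
$D_{u+v}(y_m-z_m)$. After this each $x_k$, $k\ge2$, is joined to $y_{k-1},y_k$ by $D^+_v,D^-_v$, and to
$z_{k-1},z_k$ by $D^+_u,D^-_u$.

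Define $Q_0=1$ and
$$
Q_m(v)f(z)=\int\prod_{k=1}^mD^-_v(x_k-z_{k-1})D^+_v(x_k-z_k)f(x)\,dx,\qquad z_0=0.
$$
The move with $y_m=\infty$ gives $Q_m(v)\cL_m(u)=\beta(u,v)\cL_m(u)Q_{m-1}(v)$. Therefore
\begin{equation}
Q_m(v)\Psi_{u_1,\dots,u_m}=\prod\nolimits_j\beta(u_j,v)\cdot\Psi_{u_1,\dots,u_m}.
\label{eq:Q}
\end{equation}

For a function $W\ge0$ on $\R^d$ let $A_{u,v}[W]=\int\Psi_u\Psi_v\,W(x_n)\,dx$. Let $y$, $z$ be the
integration variables of $\cL_n(u_1)$, $\cL_n(v_1)$. Apply the move to $x_1,\dots,x_{n-1}$. The points
$x_n$, $y_{n-1}$, $z_{n-1}$ now form a triangle. By (\ref{eq:star}) it equals
$$
\beta(u_1,v_1)^{-1}\int D_{\mu-u_1-v_1}(x_n-x')\,D^+_{v_1}(x'-y_{n-1})\,D^+_{u_1}(x'-z_{n-1})\,dx'.
$$
The integral over $x_n$ gives $\pi^\mu\gamma(u_1+v_1)P^{u_1+v_1}W(x')$. In the variables
$(x_2,\dots,x_{n-1},x')$, the integral over $y$ is $Q_{n-1}(v_1)\Psi_{u'}$ and the integral over $z$ is
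$Q_{n-1}(u_1)\Psi_{v'}$. Here $u'=(u_2,\dots,u_n)$, $v'=(v_2,\dots,v_n)$. By (\ref{eq:Q}),
$$
A_{u,v}[W]=\pi^\mu\gamma(u_1+v_1)\prod_{j\ge2}\beta(u_j,v_1)\beta(u_1,v_j)\cdot A_{u',v'}[P^{u_1+v_1}W].
$$
For $n=1$ we have $A_{u,v}[W]=\pi^\mu\gamma(u+v)P^{u+v}W(0)$. So by induction
$$
A_{u,v}[W]=\pi^{\mu n^2}\prod_{j,k}\gamma(u_j+v_k)\prod_j(\omega(u_j)\omega(v_j))^{n-1}\cdot P^sW(0).
$$
Since $W$ is arbitrary, this is (\ref{eq:beta}). \hfill$\square$

\sm

In particular, $\Psi_u$ is finite almost everywhere for small $u_j>0$. Applying $I$, we get the same for small $u_j<0$.
By H\"older's inequality, for almost all $x$ the function $u\mapsto\Psi_u(x)$ is
holomorphic and bounded in a tube $|\Re u_j|<\epsilon$.

\sm

{\bf\punct The index transform.}
Put
$$
M(u)=\prod_{j\ne k}\frac1{\gamma(u_j-u_k)},\qquad m_c(\theta)=\frac1{|\gamma(c+i\theta)|^{2}},\qquad
c_n=n!\,\pi^{\mu n^2}\Bigl(\frac{2\pi}{\Gamma(\mu)}\Bigr)^n.
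$$
Thus $M(i\theta)=\prod_{j<k}m_0(\theta_j-\theta_k)$. Let $g(u)$ be a symmetric function, holomorphic in a tube
$|\Re u_j|<\epsilon$, with $|g(u)|\le Ce^{-c|u|^2}$ there. (In this subsection constants may depend on $n$.) Define
$$
\Phi_g=\int_{\R^n}g(i\theta)\,M(i\theta)\,\Psi_{i\theta}\,d\theta,\qquad\quad
\wt g(u)=g(u)\prod_j\omega(u_j)^{n-1}.
$$

\begin{proposition}
\label{pr:transform}
{\rm a)} $\displaystyle\|\Phi_g\|^2=c_n\int_{\R^n}|g(i\theta)|^2M(i\theta)\,d\theta$.

{\rm b)} Suppose that $\wt g$ extends holomorphically, with a bound of the same form, to the tube
$-\frac12-\epsilon<\Re u_j<\epsilon$. Then, with $\theta'=(\theta_2,\dots,\theta_n)$,
$$
\bigl\||x_n|\,\Phi_g\bigr\|^2=n\,c_n\int_{\R^n}\bigl|\wt g(-\tfrac12+i\theta_1,i\theta')\bigr|^2
\prod_{k\ge2}m_{1/2}(\theta_1-\theta_k)\,M(i\theta')\,d\theta.
$$
\end{proposition}

{\sc Proof.} Let $p(\xi)\,d\xi$ be the image of $|\Phi_g|^2dx$ under $x\mapsto\xi=\ln|x_n|^2$. We need
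$\int p\,d\xi$ and $\int pe^\xi d\xi$. Write $g^*(v)=\ov{g(\ov v)}$. In the integrals for $\Phi_g$ and $\ov{\Phi_g}$, shift
the contours to $\Re u_j=\Re v_j=\eta/2$ with a small $\eta>0$. By (\ref{eq:beta}),
$$
p(\xi)=\frac{\pi^{\mu n^2}}{\Gamma(\mu)}\int\wt g(u)\,\wt g^{\,*}(v)\,M(u)M(v)
\prod_{j,k}\gamma(u_j+v_k)\,\frac{e^{s\xi}}{\gamma(s)}\,d\Im u\,d\Im v.
$$
The Cauchy determinant
$$
\det\frac1{\sin\pi(u_j+v_k)}=
\frac{\prod_{j<k}\sin\pi(u_j-u_k)\sin\pi(v_j-v_k)}{\prod_{j,k}\sin\pi(u_j+v_k)}
$$
allows us to write
\begin{equation}
M(u)M(v)\prod_{j,k}\gamma(u_j+v_k)=H(u,v)\,\det\frac1{\sin\pi(u_j+v_k)}.
\label{eq:H}
\end{equation}
We have
$$
\gamma(w)\sin\pi w=\frac\pi{\Gamma(1-w)\Gamma(\mu-w)},\qquad
\frac1{\gamma(w)\gamma(-w)\sin\pi w}=-\frac w\pi\,\Gamma(\mu+w)\Gamma(\mu-w).
$$
So $H$ is holomorphic where $|\Re(u_j-u_k)|<\mu$, $|\Re(v_j-v_k)|<\mu$, and has at most exponential growth.
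It is skew-symmetric in $u$ and in $v$. Hence in the integral we may replace the determinant by
$n!/\prod\sin\pi w_j$, where $w_j=u_j+v_j$. Substitute $u=w/2+i\theta$, $v=w/2-i\theta$ and put
$$
h(w)=\int_{\R^n}\wt g(u)\,\wt g^{\,*}(v)\,H(u,v)\,d\theta,\qquad
q(\xi)=\int_{\Re w_j=\eta}\frac{h(w)\,e^{\xi\sum w_j}}{\prod\sin\pi w_j}\,d\Im w.
$$
The function $h$ is holomorphic and has Gaussian decay. Both $p$ and $q$ are inverse Laplace transforms with respect to $s=\sum w_j$, so
for small $s>0$
\begin{equation}
\int p(\xi)e^{-s\xi}d\xi=\frac{n!\,\pi^{\mu n^2}}{\Gamma(\mu)\gamma(s)}\int q(\xi)e^{-s\xi}d\xi.
\label{eq:laplace}
\end{equation}

As $\xi\to-\infty$ we have $q(\xi)=O(e^{\eta\xi})$. To treat $\xi\to+\infty$, move all the contours to $\Re w_j=-\eta$.
Taking the residues at $w_j=0$, we get $q(\xi)=2^nh(0)+O(e^{-\eta\xi})$.

In case b) the function $h$ is holomorphic for $-1-\eta\le\Re w_j\le\eta$, because $\mu>1/2$. Move the contours to
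$\Re w_j=-2/3$. The terms in which at least two integrations remain are $O(e^{-4\xi/3})$. In the terms with
one integration, move the contour further, past $w_j=-1$. With $e_j$ the standard basis vectors, we get
$$
q(\xi)=2^nh(0)-2^n\sum\nolimits_jh(-e_j)\,e^{-\xi}+O(e^{-(1+\eta)\xi}).
$$
So the integral on the right of (\ref{eq:laplace}) continues meromorphically, with at most simple poles at $s=0$ and
(in case b) at $s=-1$. These poles are cancelled by the zeros
$$
1/\gamma(s)\sim\Gamma(\mu)s,\qquad 1/\gamma(s)\sim-\Gamma(\mu+1)(s+1).
$$
Now $p\ge0$. By Landau's theorem, the Laplace transform of a nonnegative function is singular at its
abscissa of convergence. Hence the left side of (\ref{eq:laplace}) converges at $s=0$, and in case b) at $s=-1$. We get
$$
\int p\,d\xi=n!\,2^n\pi^{\mu n^2}h(0),\qquad
\int pe^\xi d\xi=n!\,2^n\pi^{\mu n^2}\mu\sum\nolimits_jh(-e_j).
$$

It remains to evaluate $H$ at $w=0$ and $w=-e_1$. In both cases $v=\ov u$. For generic $\theta$, the value of $H$ is the limit of the left side of
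(\ref{eq:H}) multiplied by $\prod\sin\pi w_j$. A diagonal factor $\gamma(w_j)\sin\pi w_j$ gives $\pi/\Gamma(\mu)$ at $w_j=0$ and
$\pi/\Gamma(\mu+1)$ at $w_j=-1$. A pair $j<k$ with $w_j=w_k=0$ gives $m_0(\theta_j-\theta_k)$. For $w=-e_1$, a pair $(1,k)$ gives,
with $t=u_1-u_k=-\frac12+i(\theta_1-\theta_k)$,
$$
\frac{\gamma(t)\,\gamma(-1-t)}{\gamma(t)\gamma(-t)\,\gamma(1+t)\gamma(-1-t)}=m_{1/2}(\theta_1-\theta_k).
$$
Finally, $|\omega(i\theta)|=1$, and all $h(-e_j)$ are equal. \hfill$\square$

\section{The lower estimate}

{\bf\punct The estimate.}
Let $T_n$ be the operator $T_n(0)$ with all $v_k=0$. In this section $N=n-1\ge2$, and
$A\lesssim B$ means $A\le e^{C\sqrt n\ln n}B$.

\begin{proposition}
\label{pr:lower}
$\|T_n\|\gtrsim\kappa(\mu/2)^{2n-2}$.
\end{proposition}

The operators $T_n$ and $\cL_n(0)$ differ only by weights at $x_1$ and $x_n$. These weights cannot be ignored
if $|x_n|/|x_1|$ is exponentially large in $n$. We shall find $g$ such that this does not happen on the bulk
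of $\Phi_g$.

Put
$$
\rho(\theta)=\frac1{\mu\cosh(\pi\theta/\mu)},\qquad
G(u)=\pi^{-\mu}\kappa(\tfrac\mu2+u)\kappa(\tfrac\mu2-u).
$$
The Fourier transform of $\rho$ is $1/\cosh(\mu t/2)$. By (\ref{eq:func}),
$(G\omega)(u)=\pi^{-\mu-2u}\kappa(\frac\mu2+u)^2$. This function is holomorphic for $-3\mu/2<\Re u<\mu/2$.
By (\ref{eq:malm}),
\begin{equation}
\ln m_c(\theta)=\int_0^\infty\Bigl(2(\mu-2c)e^{-t}-
2\,\frac{e^{-ct}-e^{-(\mu-c)t}}{1-e^{-t}}\cos\theta t\Bigr)\frac{dt}t.
\label{eq:m}
\end{equation}
Convolution with $\rho$ divides $\cos\theta t$ by $\cosh(\mu t/2)$. Comparing with (\ref{eq:kappa}), we get
\begin{equation}
\bigl|(G\omega)(-c+i\theta)\bigr|^2=\exp\bigl(-(\rho*\ln m_c)(\theta)\bigr),\qquad c=0,\ \tfrac12.
\label{eq:key}
\end{equation}
The proof rests on the fact that a single function $G\omega$ serves both values of $c$.
Denote $U=\rho*\ln m_0$, so that $G(i\theta)^2=e^{-U(\theta)}$. The function $U$ is even, and $U''$ is bounded.

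\sm

{\bf\punct A logarithmic gas.}
Consider the probability measure on $\R^N$ with density
$$
\frac1Y\prod_ke^{-NU(\theta_k)-2\theta_k^2}\prod_{k<l}m_0(\theta_k-\theta_l).
$$
Let $\E$ be the expectation with respect to it. Let $\sigma=\sum_k\delta_{\theta_k}-N\rho$, a signed measure of
total mass $0$, and let $\widehat\sigma$ be its Fourier transform. Put
$$
\Xi=\int_0^\infty e^{-t/N}|\widehat\sigma(t)|\,\frac{dt}t,\qquad \sigma_c=\sigma*\ln m_c.
$$

\begin{lemma}
\label{l:gas}
{\rm a)} $\E\,e^{A\Xi}\lesssim1$ for each fixed $A>0$.

{\rm b)} For all $\theta$ we have $\sigma_0(\theta)\le C\Xi+C$ and $|\sigma_{1/2}(\theta)|\le C\Xi$.

{\rm c)} Fix $A>0$. The mean of $\sigma_0$ with respect to the Gaussian law proportional to $e^{-(An+2)\theta^2}d\theta$ is at least $-C\Xi$.
\end{lemma}

{\sc Proof.} Set $\ell(\theta)=\ln m_0(\theta)+\ln(1+(N\theta)^{-2})$. Then
$$
\ln m_0\le\ell,\qquad U\le\rho*\ell\le U+C/N,\qquad \ell(0)\ge-C\ln N.
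$$
By (\ref{eq:m}),
$$
\ell(\theta)=\int_0^\infty\bigl(2\mu e^{-t}-b(t)\cos\theta t\bigr)\frac{dt}t,\qquad
b(t)=2e^{-t/N}+2\,\frac{e^{-t}-e^{-\mu t}}{1-e^{-t}}.
$$
Since $\mu\ge1$, we have $2e^{-t/N}\le b(t)\le Ce^{-t/N}$. Hence $\sigma_0\le\sigma*\ell+C\le C\Xi+C$.
The other claims in b), c) also follow from (\ref{eq:m}), since in each case the coefficient of the cosine is $O(e^{-t/N})$.

To prove a), put
$$
\cE=-\iint\ell(\theta-\theta')\,d\sigma(\theta)\,d\sigma(\theta')=\int_0^\infty b(t)|\widehat\sigma(t)|^2\frac{dt}t.
$$
Expanding the double integral, we get
$$
\sum_{k<l}\ln m_0(\theta_k-\theta_l)-N\sum_kU(\theta_k)\le-\frac\cE2-\frac{N^2}2\int U\rho+CN\ln N.
$$
Jensen's inequality for the measure $\rho^{\otimes N}$ gives $\ln Y\ge-\frac{N^2}2\int U\rho-CN$. So the quantity
$V=\cE/2+\sum\theta_k^2$ satisfies $\E\,e^V\le e^{CN\ln N}$.

For $t<1/N$ use the bound $|\widehat\sigma(t)|\le t(\sum|\theta_k|+CN)$. For $t>1/N$ use the Cauchy--Schwarz inequality.
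We obtain $\Xi\le C+C\sqrt{V\ln N}$. Therefore $A\Xi\le V/\sqrt N+C\sqrt N\ln N$. It remains to note that
$\E\,e^{V/\sqrt N}\le(\E\,e^V)^{1/\sqrt N}$. \hfill$\square$

\sm

{\bf\punct Proof of Proposition \ref{pr:lower}.}
Take
$$
g(u)=\prod_{j=1}^nG(u_j)^Ne^{u_j^2},\qquad\Phi=\Phi_g.
$$
Both parts of Proposition \ref{pr:transform} apply. Single out one variable $\theta$, and treat the other $N$ variables
as the gas. By (\ref{eq:key}),
$$
\|\Phi\|^2=c_nY\,\E\!\int e^{-2\theta^2+\sigma_0(\theta)}d\theta,\qquad
\bigl\||x_n|\Phi\bigr\|^2=nc_nY\,\E\!\int e^{\frac12-2\theta^2+\sigma_{1/2}(\theta)}d\theta.
$$
The function $g$ is even, so $I\Phi=\Phi$. Lemma \ref{l:gas} gives
\begin{equation}
\|\Phi\|^2\lesssim c_nY,\qquad
\bigl\||x_1|^{-1}\Phi\bigr\|^2=\bigl\||x_n|\Phi\bigr\|^2\lesssim c_nY.
\label{eq:flat}
\end{equation}

Choose $A>0$ such that $U(\theta)\le U(0)+2A\theta^2$. Let $\Phi'$ be the transform of $g(u)\sum_je^{Anu_j^2}$.
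By Proposition \ref{pr:transform}.a, $\|\Phi'\|\le n\|\Phi\|$. Polarizing the same identity, we get
$$
\la\Phi,\Phi'\ra=nc_nY\,\E\!\int e^{-(An+2)\theta^2+\sigma_0(\theta)}d\theta\gtrsim c_nY.
$$
Here we used Jensen's inequality in $\theta$, Lemma \ref{l:gas}.c, and the bound $\E\,e^{-C\Xi}\ge1/\E\,e^{C\Xi}$.

Let $\Phi_r$ be $\Phi$ multiplied by the indicator of the set $\{|x_1|\ge1/r,\ |x_n|\le r\}$. By (\ref{eq:flat}),
$\|\Phi-\Phi_r\|^2\lesssim r^{-2}c_nY$. So for $r=e^{C\sqrt n\ln n}$ with $C$ large enough,
\begin{equation}
|\la\Phi_r,\Phi'\ra|\gtrsim c_nY.
\label{eq:below}
\end{equation}

Now we estimate the same scalar product from above. Since $\Psi_u$ is symmetric,
$$
\Phi'=n\int e^{-An\theta^2}\cL_n(i\theta)F_\theta\,d\theta.
$$
Here $F_\theta$ is the transform, in $N$ variables, of the function
$$
g(i\theta,u_1,\dots,u_N)\prod\nolimits_k\bigl(\gamma(i\theta-u_k)\gamma(u_k-i\theta)\bigr)^{-1}.
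$$
By Proposition \ref{pr:transform}.a and Lemma \ref{l:gas},
$$
\|F_\theta\|^2=c_{n-1}Y\,e^{NU(\theta)-2\theta^2}\,\E\,e^{2\sigma_0(\theta)}
\lesssim c_{n-1}Y\,e^{NU(0)+2An\theta^2-2\theta^2}.
$$
On the support of $\Phi_r$, the modulus of the kernel of $\cL_n(i\theta)$ is at most $(1+r^2)^\mu$ times the kernel of $T_n$.
Therefore
$$
|\la\Phi_r,\Phi'\ra|\lesssim\|T_n\|\,(c_nY)^{1/2}(c_{n-1}Y)^{1/2}\,e^{NU(0)/2}.
$$
Together with (\ref{eq:below}) this gives
$$
\|T_n\|\gtrsim(c_n/c_{n-1})^{1/2}\,G(0)^N\gtrsim\bigl(\pi^\mu G(0)\bigr)^N=\kappa(\mu/2)^{2n-2}.
\eqno\square
$$

\section{Proofs of the theorems}

{\bf\punct Proof of Theorem \ref{th:1}.}
Let $S$ be an operator with a symmetric nonnegative kernel, and let $\psi\in L^2$ be positive almost everywhere. Then
\begin{equation}
\|S\|=\limsup_{l\to\infty}\la S^l\psi,\psi\ra^{1/l}.
\label{eq:perron}
\end{equation}
Indeed, suppose that $t$ exceeds the right side. Then $f=\sum_lt^{-l}S^l\psi$ lies in $L^2$ and satisfies $Sf\le tf$,
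so $\|S\|\le t$ by the Schur test. The opposite inequality is obvious.

{\it Step 1: the case $a_e=\mu/2$.} For a rectangle with $J=2l$, $K=2n-2$ we have
$Z(R)=\la(T_nT_n^*)^l\psi,\psi\ra$, where $\psi=\prod(1+|x_k|^2)^{-\mu}$. Fix a small $\tau>0$.
By (\ref{eq:perron}) and Proposition \ref{pr:lower}, there are even $J,K>1/\tau$ such that
\begin{equation}
\ln Z(R)-JK\ln\kappa(\mu/2)-(J+K)\ln C_1\ge-\tau^2JK.
\label{eq:iso}
\end{equation}

{\it Step 2: arbitrary exponents.} Let $R$ be any rectangle of this size, and let $u_j$, $v_k$ be as in the theorem.
Denote by $Z(\zeta)$, $a_e(\zeta)$ the integral and the exponents for the sequences $\zeta u_j$, $\zeta v_k$. By Lemma \ref{l:rect},
$$
F(\zeta)=Z(\zeta)\Big/\Bigl(C_1^{J+K}\prod\kappa(a_e(\zeta))\Bigr)
$$
is holomorphic in the disc $|\zeta|<1$, and $|F|\le1$ there. By (\ref{eq:iso}), $\ln F(0)\ge-\tau^2JK$.

The mean of $\ln|F|$ over the circle $|\zeta|=1-\tau$ is at least $\ln F(0)$. So the arc $|\arg\zeta|\le\tau$
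contains a point $\zeta_0$ with $\ln|F(\zeta_0)|\ge-\pi\tau JK$. We have $|\zeta_0-1|\le2\tau$ and
$Z(\Re\zeta_0)\ge|Z(\zeta_0)|$. The function $\ln\kappa$ is Lipschitz near $[0,\mu-\delta]$. Hence
$$
\ln Z(\Re\zeta_0)\ge\sum\ln\kappa(a_e)-C\tau JK,
$$
with $C$ depending only on $d$ and $\delta$. The function $\ln Z(\zeta)$ is convex for real $\zeta$, and $|\ln Z(0)|\le CJK$. So we may
extrapolate from the points $0$ and $\Re\zeta_0$ to the point $1$:
\begin{equation}
\ln Z(R)\ge\sum_{e\subset R}\ln\kappa(a_e)-C\tau JK.
\label{eq:block}
\end{equation}
Also, by Fatou's lemma as $\zeta\uparrow1$, the bound of Lemma \ref{l:rect} holds for the given exponents and for rectangles of any size.

{\it Step 3: domains.} Pack $\Omega_L$ with disjoint rectangles of size $J\times K$, with period $(J+2,K+2)$. At most $C\tau L^2+o(L^2)$ vertices
and edges are left over. Treat each of these vertices as a one-point set. Then (\ref{eq:super}) and (\ref{eq:block}) give the inequality
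$\ge$ in (\ref{eq:main}), since $\tau$ is arbitrary.

Let $R'\supset\Omega_L$ be a rectangle with sides $O(L)$. The same argument gives the lower estimate for $R'\setminus\Omega_L$.
By (\ref{eq:super}), $Z(\Omega_L)\le Z(R')/Z(R'\setminus\Omega_L)$. Now Lemma \ref{l:rect} for $R'$ gives finiteness and the
inequality $\le$. \hfill$\square$

\sm

{\sc Remark.} Step 3 is unaffected if we change $\Omega_L$ by $o(L^2)$ vertices inside $R'$. So on the honeycomb lattice with exponents
$\mu-\alpha_j$ we may take a union of complete stars with centers in one sublattice. Integrating over the centers by (\ref{eq:star}), we get a
union of triangles with exponents $\alpha_j$. By (\ref{eq:func}),
$\prod\kappa(\mu-\alpha_j)=\pi^\mu\prod\gamma(\alpha_j)\kappa(\alpha_j)$, so (\ref{eq:main}) is preserved.
A piece of the triangular lattice lies between two such unions that differ by $o(L^2)$ vertices, and in the spherical form adding edges increases $Z$.
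This proves (\ref{eq:main}) for the triangular lattice. \hfill$\boxtimes$

\sm

{\bf\punct Proof of Theorem \ref{th:2}.}
Let $|p_k|=(-\Delta_k)^{1/2}$, and for $t=(t_1,\dots,t_N)$ put
$$
A(t)=\prod_k|x_k-x_{k+1}|^{-t_k}\prod_k|p_k|^{-t_k}.
$$
Then $\cB_N=\mathrm{const}\cdot AA^*$ with $A=A(a,\dots,a)$. Let $a'=aN/(N-1)$; by assumption $a'<\mu$.

Suppose that $t_N=0$ and the other $t_k$ equal $a'$. Then $A(t)$ is the ordered product of the operators $|x_k-x_{k+1}|^{-a'}|p_k|^{-a'}$,
$k=1,\dots,N-1$. Each of them is bounded by the Stein--Weiss inequality: $|x|^{-a'}|p|^{-a'}$ is bounded in $L^2(\R^d)$ for $0\le a'<d/2$, see \cite{SW}.
The same holds for the cyclic shifts of $t$. Imaginary parts of $t_k$ give unitary factors, so by Stein's interpolation theorem
the set of real $t$ with bounded $A(t)$ is convex. It contains $(a,\dots,a)$, hence $\cB_N$ is bounded.

Put $z=\kappa(a)\kappa(\mu-a)$. Let $Z_{N,M}$ be the integral (\ref{eq:Z}) for an $N\times M$ block with sides parallel to the edges.
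Let $Z^\circ_{N,M}$ be the integral for the cylinder made of $M$ rings of length $N$. Then
$$
Z^\circ_{N,M}=\la\cB_N^{M-1}\psi,\psi\ra,\qquad\psi=X^{1/2}\prod(1+|x_k|^2)^{a-\mu}.
$$
Here $\|\psi\|^2=Z^\circ_{N,1}$ is finite: on the sphere, H\"older's inequality bounds a ring by paths with exponent $a'<\mu$. By (\ref{eq:perron}),
$\|\cB_N\|=\limsup_M(Z^\circ_{N,M})^{1/M}$.

Removing edges, we get $Z^\circ_{N,lN}\ge(Z_{N,N})^l$. So $\|\cB_N\|\ge Z_{N,N}^{1/N}=z^{N+o(N)}$ by Theorem \ref{th:1}.

For the opposite estimate, read the cylinder in the other direction. Let $S$ be the symmetric transfer operator which adds one column of $M$ vertices, in the spherical form.
Copies of a block fill large squares. So (\ref{eq:super}) and Theorem \ref{th:1} give $Z_{N,M}\le z^{NM}$ for all $N$, $M$. By (\ref{eq:perron}), $\|S\|\le z^M$.
Fix $l$ with $2l>\mu/(\mu-a)$. In terms of the Hilbert--Schmidt scalar product,
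$$
Z^\circ_{N,M}=\la S^{N-2l}S^l,S^l\ra_{HS}\le\|S\|^{N-2l}\,Z^\circ_{2l,M}.
$$
Taking $M$-th roots, we get $\|\cB_N\|\le z^{N-2l}\|\cB_{2l}\|$. \hfill$\square$

\sm

{\bf\punct Proof of Theorem \ref{th:3}.}
We have $W_a(\lambda,\nu)=V_a(\lambda+\nu)V_a(\lambda-\nu)$, where $V_a$ is the even function
$$
V_a(\lambda)=\frac{\Gamma(\frac{1-a}2+\lambda)\,\Gamma(\frac{1-a}2+\ov\lambda)}
{\Gamma(\frac{1+a}2+\lambda)\,\Gamma(\frac{1+a}2+\ov\lambda)}.
$$
For $0\le a<1$ it is positive and continuous, and $V_a(\lambda)\sim|\lambda|^{-2a}$ at infinity. Put $z=\lambda^2$.

{\it The lower estimate.} For $r\ge1$ let $Z^r_\Lambda$ be the integral with the boundary weights $r^{b_p}(r^2+|z_p|^2)^{-b_p}$. Thus $Z^1_\Lambda=Z_\Lambda$.
Substitute $z_p=rx_p$ and let $r\to\infty$. The measure $r^{-2}d\lambda$ tends to the Lebesgue measure $dx$. The function $r^{2a}W_a$ tends to $D_a$, locally uniformly off
the diagonal. The powers of $r$ cancel, because the exponents at each vertex sum to $2$. Hence for each fixed rectangle
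$$
\liminf_{r\to\infty}Z^r_\Lambda(R)\ge Z(R).
$$
Next, with $c$ independent of $r$,
$$
W_a(\lambda,\lambda')\ge c\,r^{2a}(r^2+|z|^2)^{-a}(r^2+|z'|^2)^{-a}.
$$
So $Z^r_\Lambda$ satisfies (\ref{eq:super}) up to a factor $c$ for each edge between $\Omega$ and $\Omega'$. For a single vertex, $Z^r_\Lambda$ is bounded below uniformly in $r$.
Finally, $Z_\Lambda(\Omega)\ge r^{-\sum b_p}Z^r_\Lambda(\Omega)$, and $\sum b_p=o(L^2)$ for our domains. Choose $R$ as in (\ref{eq:block}), and then a large $r$.
The packing argument of Step 3 gives the lower estimate for $\Omega_L$ and for $R'\setminus\Omega_L$.

{\it The upper estimate.} By Step 3, it is enough to prove Lemma \ref{l:row} with $v_k=0$, for the kernels $W_a$ and even functions on $\Lambda$.
We take $f_k$ smooth, and we take $f_k$, $g$ with compact supports that avoid the point $0$ in each variable. Property (i) is clear, and $W_a$ is smooth for $0\le\Re a<1$.
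It remains to check the analog of (ii).

Let $\cP^t$ be the operator with the kernel $W_{1-t}/(\pi\gamma(t))$. Let $f$ be a smooth even function with compact support in $\Lambda\setminus0$, and let $\lambda\ne0$.
As $\Re t\downarrow0$, the kernel becomes singular only where $\nu\mp\lambda=is/2$ and $t\pm is=0$. The two factors $V_{1-t}$ are never singular at the same point, since $\lambda,\nu\ne0$.
Near a singularity the kernel is a smooth function times
$$
\frac{2t}{t^2+s^2}=\frac1{t+is}+\frac1{t-is}.
$$
Cauchy integrals of smooth functions are continuous up to the boundary. So $\cP^tf(\lambda)$ is continuous up to the line $\Re t=0$, with at most exponential growth in $t$.

For real $t\downarrow0$ we have $1/\gamma(t)\sim t$, $V_{1-t}(is/2)\sim4/(t^2+s^2)$ near $s=0$, and $V_1(2\lambda)=|2\lambda|^{-2}$. This gives $\cP^tf\to f$ locally uniformly on $\Lambda\setminus0$. By (\ref{eq:chain}),
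$$
\|\cP^tf\|^2=\la\cP^{2\Re t}f,f\ra\to\|f\|^2\qquad\text{as }\Re t\downarrow0.
$$
By Fatou's lemma, $\cP^t$ is a contraction for imaginary $t$. This is all that the proof of Lemma \ref{l:row} uses. \hfill$\square$

\section{Final remarks}

{\bf\punct The inversion method.}
Its hypothesis has two parts, and they have different proofs here. Analyticity in the strip, together with unitarity on the two boundary lines, gives
only an inequality (Section 2). Equality means that the zeros of the partition function do not contribute to the free energy.
By the maximum principle it is enough to check this at a single interior point, and that is where the beta-integral is needed. At this point our estimates are quantitative:
$$
e^{-C\sqrt n\ln n}\le\kappa(\mu/2)^{2-2n}\,\|T_n\|\le C_0.
$$

{\bf\punct Cases not covered.}
For $d=1$ the upper estimate holds with the same proof. Our proof of the lower estimate fails, since the poles of $H$ reach the shifted contour in
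Proposition \ref{pr:transform}.b. We have not treated the torus, where one must first divide by the infinite volume of the conformal group.
Nor have we treated Baxter graphs other than those described after Theorem \ref{th:1}.

\begin{thebibliography}{99}
\small

\bibitem{BDKKZ} Basso B., Dixon L.~J., Kosower D.~A., Krajenbrink A., Zhong D.-l.,
{\it Fishnet four-point integrals: integrable representations and thermodynamic limits.} JHEP 07 (2021), 168.

\bibitem{BZ} Basso B., Zhong D.-l., {\it Continuum limit of fishnet graphs and AdS sigma model.} JHEP 01 (2019), 002.

\bibitem{Bax} Baxter R.~J., {\it Exactly solved models in statistical mechanics.} Academic Press, 1982.

\bibitem{BG} Ben Arous G., Guionnet A., {\it Large deviations for Wigner's law and Voiculescu's non-commutative entropy.}
Probab. Theory Related Fields 108 (1997), 517--542.

\bibitem{DFO} Derkachov S., Ferrando G., Olivucci E., {\it Mirror channel eigenvectors of the $d$-dimensional fishnets.} JHEP 12 (2021), 174.

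\bibitem{DKO} Derkachov S., Kazakov V., Olivucci E., {\it Basso--Dixon correlators in two-dimensional fishnet CFT.} JHEP 04 (2019), 032.

\bibitem{DKM} Derkachov S.~E., Korchemsky G.~P., Manashov A.~N., {\it Noncompact Heisenberg spin magnets from high-energy QCD: I.
Baxter $Q$-operator and separation of variables.} Nuclear Phys. B 617 (2001), 375--440; arXiv:hep-th/0107193.

\bibitem{DM} Derkachov S.~E., Manashov A.~N., {\it On complex gamma-function integrals.} SIGMA 16 (2020), 003.

\bibitem{GGR} Gelfand I.~M., Graev M.~I., Retakh V.~S., {\it Hypergeometric functions over an arbitrary field.}
Russian Math. Surveys 59 (2004), 831--905.

\bibitem{GK} G\"urdo\u gan \"O., Kazakov V., {\it New integrable 4D quantum field theories from strongly deformed planar
$\mathcal N=4$ supersymmetric Yang--Mills theory.} Phys. Rev. Lett. 117 (2016), 201602.

\bibitem{Kel} Kels A.~P., {\it A new solution of the star-triangle relation.} J. Phys. A 47 (2014), 055203.

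\bibitem{Man} Manashov A.~N., {\it Unitarity of the SoV transform for $\mathrm{SL}(2,\C)$ spin chains.} SIGMA 19 (2023), 086; arXiv:2303.11461.

\bibitem{Ner} Neretin Yu.~A., {\it An analog of the Dougall formula and of the de Branges--Wilson integral.} arXiv preprint, December 2018.

\bibitem{SS} Sarkissian G.~A., Spiridonov V.~P., {\it The endless beta integrals.} SIGMA 16 (2020), 074.

\bibitem{SW} Stein E.~M., Weiss G., {\it Fractional integrals on $n$-dimensional Euclidean space.} J. Math. Mech. 7 (1958), 503--514.

\bibitem{Zam} Zamolodchikov A.~B., {\it ``Fishing-net'' diagrams as a completely integrable system.} Phys. Lett. B 97 (1980), 63--66.

\end{thebibliography}

\end{document}
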